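# Lifetime of Quasi-stationary States of Two-Dimensional Electron Plasma: A Lower Bound beyond $N^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ strongly magnetized electrons in a cylindrical trap, that is, $N$ identical point vortices in a disk with the unregularized logarithmic interaction. The initial positions are drawn independently from a smooth positive density that has negative derivative as a function of $r^2$. We prove that, with probability tending to one, the coarse-grained density stays within $O(\sqrt{\log N/N})$ of this profile up to time $N^{1/2+\kappa}$, where $\kappa>0$ is an absolute constant. During this time radial observables change by only $O(\log N/N)$, far less than their sampling noise. The profile need not be close to thermal equilibrium. It follows that infinitely many different states with the same energy and angular momentum persist, so that ergodicity fails on this time scale.

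**Keywords:** non-neutral plasma, point vortices, quasi-stationary state, ergodicity, kinetic blocking

## 1. Introduction

Particles with a long-range interaction usually relax in two stages. Collective motion first produces a quasi-stationary state, which the discreteness of the particles then slowly erodes. A magnetized electron column is a clean example. Its guiding centers move as point vortices, and its continuum limit is the two-dimensional (2-d) Euler equation.

Several variational principles have been proposed for the resulting state. They include Onsager's statistics [1], the maximum fluid entropy [2], and the minimum enstrophy together with its Tsallis formulation [3]. The experiment of Huang and Driscoll favored the minimum enstrophy state [4].

Kawahara and Nakanishi tested these principles by simulation [5]. They found two initial states with equal energy and angular momentum that settle into different single-peaked states, and concluded that the system is not ergodic. They also reported preliminary evidence for a later relaxation over a time proportional to $N$.

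For the Euler equation, such memory is understood through the Casimir constants [6]. Point vortices do not conserve coarse-grained Casimirs, however, and the known quasi-periodic vortex motions concern special configurations [7]. Formal kinetic theory predicts that the collision term of order $1/N$ vanishes when the angular velocity is monotonic [8]. This is called kinetic blocking, and relaxation is then expected to take a time of order $N^2$ [9].

Rigorous results cover much shorter times. The mean-field limit holds for the singular interaction [10], but its error bounds grow exponentially in time and are useful only up to order $\log N$. Caglioti and Rousset reached algebraic times near stable states of Vlasov and vortex models, notably $N^{1/8}$ in the Vlasov case [11]. To our knowledge, these results require a regularized interaction. Duerinckx and Jabin studied a tagged vortex in a thermal background over algebraic times, also for smooth interactions [12]. Their work on singular interactions concerns the linearized dynamics around a Gibbs state [13].

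Here we prove the lower bound $N^{1/2+\kappa}$ for the lifetime of single-peaked states in the exact point vortex model of ref. 5, mirror charges included. We also show that no relaxation at rate $1/N$ takes place in this interval. The numerical observation of nonergodicity thereby becomes a theorem on this time scale, for families of states with arbitrarily many parameters.

The proof attaches an almost invariant $N$-particle ensemble to each profile. Estimating approximate constants of motion in the mean is an idea from averaging theory in the thermodynamic limit [14]. Correcting a measure to control its transport by a Hamiltonian flow is familiar from dispersive equations [15].

Section 2 defines the model and treats its linearization. Section 3 constructs the approximate constants and the ensemble. The main theorem and its consequences are proved in §4 and discussed in §5.

## 2. Model System and its Behavior

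### 2.1 Equations of motion

We scale the wall radius and the total circulation to one, so that the rotation period is of order one. Points of the unit disk $D$ are identified with complex numbers. We write $x^\perp=ix$, $\partial_\theta=x^\perp\cdot\nabla$ and $\zeta(x)=1-|x|^2$. The positions $X=(x_1,\dots,x_N)$ obey

$$
\dot x_i=\frac1N\sum_{j\ne i}K(x_i,x_j)+\frac1NK_0(x_i),\qquad K=-\nabla_x^\perp G,\qquad K_0=\frac{x^\perp}{2\pi\zeta}, \tag{1}
$$

where

$$
G(x,y)=\frac1{2\pi}\log\frac{|1-x\bar y|}{|x-y|}=\frac1{4\pi}\log\Big(1+\frac{\zeta(x)\zeta(y)}{|x-y|^2}\Big) \tag{2}
$$

is the Dirichlet Green function of $-\Delta$. We also write $G$ for the corresponding integral operator. The flow $X_t$ exists for all time for almost every initial state and preserves Lebesgue measure [16].

Put $\Lambda(d)=\log(4/d)$. Since $|1-x\bar y|\ge\max(|x-y|,1-|x|)$, we have

$$
0\le G\le C\Lambda(|x-y|),\quad |\nabla_x^jG|\le \frac C{|x-y|^{j}}\ \ (j=1,2),\quad |K(x,y)+K(y,x)|\le\frac C{|1-x\bar y|}, \tag{3}
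$$

and $|1-x\bar y|^{-1}\in L^s(D^2)$ for $s<3$.

Throughout, $N$ is large. The positive constants $C,c$ may depend on the profile $n$ and the observable $f$ introduced below, but not on $N$.

### 2.2 Constants of dynamics and coarse graining

The energy and the angular momentum,

$$
H=\frac1{2N^2}\Big(\sum_{i\neq j}G(x_i,x_j)+\sum_i\frac{\log\zeta(x_i)}{2\pi}\Big),\qquad L=\frac1N\sum_i|x_i|^2,
$$

are conserved. For independent samples from a bounded density $n$, they converge in probability to $H[n]=\frac12\int nGn$ and $L[n]=\int|x|^2n$.

We observe the empirical measure $\mu=N^{-1}\sum_i\delta_{x_i}$ through the coarse-grained distance

$$
\|\mu-n\|_*=\sup\Big\{\int u\,d(\mu-n):\ \mathrm{Lip}(u)\le1,\ u|_{\partial D}=0\Big\}.
$$

A *test function* will mean a function $u\in C^2(\bar D)$ that vanishes on the wall. By eq. (1),

$$
\frac d{dt}\sum_iu(x_i)=\frac1{2N}\sum_{i\ne j}h_u(x_i,x_j)+\frac1N\sum_i(\nabla u\cdot K_0)(x_i), \tag{4}
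$$

where $h_u(x,y)=\nabla u(x)\cdot K(x,y)+\nabla u(y)\cdot K(y,x)$.

Both $h_u$ and $\nabla u\cdot K_0$ are bounded by $C\|u\|_{C^2}$, as in Delort's symmetrization [17]. Indeed, $h_u$ is the derivative of $G$ along $(\nabla^\perp u(x),\nabla^\perp u(y))$. By eq. (2) it is bounded in absolute value by the same derivative of $\log(\zeta(x)\zeta(y)/|x-y|^2)$. It remains to use that $\nabla u$ is Lipschitz and that $|\partial_\theta u|\le C\zeta\|u\|_{C^2}$.

Every function in the definition of $\|\cdot\|_*$ lies uniformly within $C\varepsilon$ of a test function of $C^2$ norm at most $C/\varepsilon$. Hence every trajectory satisfies

$$
\Big|\frac d{dt}\int u\,d\mu_t\Big|\le C\|u\|_{C^2},\qquad \|\mu_t-\mu_s\|_*\le C|t-s|^{1/2}. \tag{5}
$$

### 2.3 Stability of single-peaked states

We call a probability density $n(x)=\rho(|x|^2)$ *admissible* if $\rho\in C^\infty[0,1]$, with $\rho>0$ and $\rho'<0$ on $[0,1]$. Fix such a density. Then $\nabla n=-\sigma x$ with $\sigma$ smooth and positive, and

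$$
\int K(x,y)n(y)\,dy=\Omega(x)x^\perp,\qquad \Omega(x)=\frac12\int_0^1\rho(s|x|^2)\,ds. \tag{6}
$$

As a function of $r=|x|$, the angular velocity satisfies $cr\le-\Omega'\le Cr$.

The field $K(\cdot,x)$ is solenoidal and tangent to the wall, and $y\cdot K(y,x)=\partial_{\theta_y}G=-\partial_{\theta_x}G$. Integration by parts therefore gives

$$
\int\nabla u(y)\cdot K(y,x)\,n(y)\,dy=-\partial_\theta(G\sigma u)(x). \tag{7}
$$

This holds for $u\in C^1(\bar D)$, and also when $u$ has a logarithmic singularity away from $x$. Thus

$$
\int h_u(x,y)n(y)\,dy=\mathcal Lu(x),\qquad \mathcal L=\partial_\theta(\Omega-G\sigma).
$$

The operator $\mathcal L$ generates the linearized evolution of observables. It satisfies

$$
\sigma^{1/2}\mathcal L\sigma^{-1/2}=\partial_\theta\mathcal A,\qquad \mathcal A=\Omega-V,\qquad V=\sigma^{1/2}G\sigma^{1/2},
$$

where $\mathcal A$ is bounded and self-adjoint on $L^2(D)$ and preserves each angular mode.

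Since $-\Delta[r(\Omega-\lambda)e^{\pm i\theta}]=\sigma re^{\pm i\theta}$ for every $\lambda$, the functions $v_\pm=\sigma^{1/2}re^{\pm i\theta}$ are eigenfunctions of $\mathcal A$ with eigenvalue $\Omega(1)$. These are the diocotron modes. Let $\Pi$ be the orthogonal projection onto the complement of $v_\pm$ and the radial functions. We need a quantitative form of the continuity of the remaining spectrum.

**Lemma 1.** *For every test function $u$ in a single angular mode $m\neq0$ and every interval $I$,*

$$
\|1_I(\mathcal A)\Pi\sigma^{1/2}u\|_2\le C|I|^{1/4}\|u\|_{C^2},
$$

*with $C$ independent of $m$.*

The proof uses the classical substitution for Rayleigh's equation [18] and the exact solvability of the mode $|m|=1$ [19].

*Proof.* Let $I=[\lambda-\eta,\lambda+\eta]$ with $\eta\le1$, and put $\varepsilon=\eta^{1/2}$. Take a unit vector $v$ of mode $m$ in the range of $1_I(\mathcal A)\Pi$. We identify functions with their radial factors, which we may take to be real. Set

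$$
\delta=\sigma^{1/2}v,\qquad \psi=G\delta,\qquad e=(\Omega-\lambda)\delta-\sigma\psi .
$$

Then $\|e\|_2\le C\eta$, and we must show that $|(u,\delta)|\le C\eta^{1/4}\|u\|_{C^2}$. With $\varphi=r(\Omega-\lambda)$ and $\mathcal W=r(\varphi\psi'-\varphi'\psi)$, differentiation gives

$$
\mathcal W'=(m^2-1)\varphi\psi/r-r^2e. \tag{8}
$$

*Case $|m|\ge2$.* The functions $(\psi'\mp m\psi/r)e^{i(m\pm1)\theta}$ are bounded in $H^1(D)$ by elliptic regularity. They have nonzero angular modes, so they are bounded pointwise by the inequality $\sup|q|^2\le\int(|q'|^2+|q|^2/r^2)r\,dr$. Hence $|\psi'|+|\psi|/r\le C$. Equation (8) yields

$$
\Big(r\psi\psi'-\psi^2-\frac{r\Omega'\psi^2}{\Omega-\lambda}\Big)'=\Big(\frac{\mathcal W\psi}{\varphi}\Big)'=\frac{\mathcal W^2}{r\varphi^2}+(m^2-1)\frac{\psi^2}r-\frac{re\psi}{\Omega-\lambda}. \tag{9}
$$

With $e=0$, integration of eq. (9) excludes eigenvalues outside the range of $\Omega$. Since $V$ is compact, the spectrum lies in that range. After doubling $I$, we may assume that $\lambda$ does too.

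The set $\{|\Omega-\lambda|\le\eta\}$ has area at least $c\eta$, and $\psi$ has $L^2$ norm at most $C\eta$ on it. It therefore contains a radius $r_*$ with $|\psi(r_*)|\le C\varepsilon$. On the layer $\{|\Omega-\lambda|\le\varepsilon\}$ we have $|r^2-r_*^2|\le C\varepsilon$, and consequently $\psi^2+r|\psi|\le C\varepsilon$.

Now integrate eq. (9) outside this layer. The boundary terms vanish at $r=0,1$ and are $O(\varepsilon)$ at the edges of the layer. The last term contributes $O(\eta/\varepsilon)=O(\varepsilon)$. Thus $\|\psi\|_2^2\le C\varepsilon$, and $(u,\delta)=(-\Delta u,\psi)$ has the required bound.

*Case $|m|=1$.* Put $q_\delta=\int_0^r\delta(s)s^2ds$ and $p_\delta=q_\delta/(r^3\Omega')$, and define $q_e,p_e$ in the same way. Poisson's equation gives $q_\delta=-r^3(\psi/r)'$, and orthogonality to $v_\pm$ gives $q_\delta(1)=0$. Integrating eq. (8), we find $p_e=(\Omega-\lambda)p_\delta+\psi/r$. Hence

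$$
p_e'=(\Omega-\lambda)p_\delta'. \tag{10}
$$

Two integrations by parts give

$$
\int_0^1u\delta\,r\,dr=\int_0^1\chi p_\delta'\,dr,\qquad \chi(r)=\int_0^r(u/s)'s^3\Omega'\,ds,\qquad |\chi|\le Cr^5\|u\|_{C^2}.
$$

Since $|q_\delta|\le Cr^2\|\delta\|_2$, we have $r^5|p_\delta'|\le Cr(|\delta|+\|\delta\|_2)$, and likewise for $e$. The layer $\{|\Omega-\lambda|\le\varepsilon\}$ therefore contributes at most $C\varepsilon^{1/2}\|u\|_{C^2}$. By eq. (10), its complement contributes at most $C(\eta/\varepsilon)\|u\|_{C^2}$. ∎

## 3. Statistical Theory for Quasi-Stationary States

Let $P=n^{\otimes N}$, and denote averages by $\langle\cdot\rangle$. For a kernel $h$ of $m$ variables, $\Sigma[h]$ is the sum of $h(x_{i_1},\dots,x_{i_m})$ over ordered tuples of distinct indices. For $m=2$ we put $U_h=\Sigma[h]/2N$.

A kernel is *canonical* if its mean against $n$ in each variable vanishes. Subtracting the mean in each variable in turn makes any $h$ into a canonical kernel $\bar h$.

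We call a kernel *odd* if it is invariant under simultaneous rotation of its arguments and changes sign under simultaneous reflection. An odd function of one variable vanishes. Hence an integrable odd kernel of two variables is canonical.

### 3.1 Pair correlation

Let $f$ be a smooth function of $|x|^2\in[0,1]$, and write $\nabla f=a(x)x$. Up to a constant, $f$ is a test function. Equation (4) becomes

$$
\frac d{dt}\Sigma[f]=U_{h_f},\qquad h_f(x,y)=(a(x)-a(y))\,\partial_{\theta_x}G(x,y), \tag{11}
$$

and $h_f$ is bounded and odd. We cancel this derivative by a pair term.

**Lemma 2.** *There is a real, symmetric, canonical kernel $w=w_f$, invariant under rotations and reflections, such that*

$$
(\mathcal L_x+\mathcal L_y)w=h_f,\qquad w=bG+\tilde w. \tag{12}
$$

*Here $b$ is a smooth symmetric function of $(|x|^2,|y|^2)$, and $\tilde w\in C^{1,1/3}(\bar D^2)$ is independent of $x$ for $x$ on the wall. For $f=\log n$, the kernel can be chosen so that $w\ge-\gamma$ as an operator on $L^2(n\,dx)$, with $0<\gamma<1$.*

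*Proof.* The map $r^2\mapsto\Omega$ is a diffeomorphism, so there is a real $g\in C_c^\infty(\mathbb R)$ with $g(\Omega)=-a$. Define

$$
Q=\sigma^{-1/2}g(\mathcal A)\sigma^{-1/2},\qquad w_0=Q+a/\sigma=\sigma^{-1/2}[g(\mathcal A)-g(\Omega)]\sigma^{-1/2}.
$$

The operator $w_0$ is real and symmetric, and commutes with rotations and reflections. Because $g(\mathcal A)$ commutes with $\mathcal A$, we have $(\Omega-G\sigma)Q=Q(\Omega-\sigma G)$. Therefore

$$
(\Omega-G\sigma)w_0-w_0(\Omega-\sigma G)=aG-Ga .
$$

Applying $\partial_{\theta_x}=-\partial_{\theta_y}$ to the kernels gives $(\mathcal L_x+\mathcal L_y)w_0=h_f$.

To find the kernel of $w_0$, write $g(\lambda)=\int\hat g(t)e^{it\lambda}dt$ and use Duhamel's formula twice:

$$
e^{it\mathcal A}-e^{it\Omega}=-i\int_0^te^{i(t-s)\Omega}Ve^{is\Omega}ds-\int_0^t\!\!\int_0^se^{i(t-s)\Omega}Ve^{i(s-s')\mathcal A}Ve^{is'\Omega}ds'ds .
$$

The first term contributes $bG$, with $b=-\int_0^1g'(s\Omega(x)+(1-s)\Omega(y))\,ds$. The second contributes a superposition of the kernels

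$$
e^{i(t-s)\Omega(x)}\big[G\sigma^{1/2}e^{i(s-s')\mathcal A}\sigma^{1/2}G(\cdot,y)\big](x)\,e^{is'\Omega(y)}.
$$

The map $y\mapsto G(\cdot,y)$ is $\frac13$-Hölder into $L^3$. The norm of $e^{is\mathcal A}$ on $L^3$ is at most $C(1+|s|)$, by Duhamel's formula and the boundedness of $V:L^2\to L^\infty$. Finally, $G$ maps $L^3$ boundedly into $C^{1,1/3}$ functions that vanish on the wall.

Since $\hat g$ decays rapidly, $w_0-bG$ vanishes on the wall and its $x$-gradient is jointly $\frac13$-Hölder. By symmetry it belongs to $C^{1,1/3}(\bar D^2)$. The same formulas show that $\int w_0(x,y)n(y)dy$ is a radial $C^{1,1/3}$ function. As $\mathcal L$ annihilates radial functions, $w=\bar w_0$ satisfies eq. (12).

For $f=\log n$ we have $-a=\sigma/n>0$, so we can choose $g\ge c$ on the spectrum of $\mathcal A$. Then $1/n+w_0=Q\ge c/\sigma\ge(1-\gamma)/n$ for some $\gamma\in(0,1)$. This is the stated bound for $w_0$, and centering preserves it. ∎

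### 3.2 Approximate constants of dynamics

Define

$$
I_f=\Sigma[f]-U_{w_f}.
$$

These quantities will play the role that the Casimirs play in the continuum.

**Lemma 3.** *There are symmetric, odd, canonical kernels $J\in L^{7/5}(D^2)$ and $B\in L^{5/2}(D^3)$ such that*

$$
\dot I_f=N^{-2}\big(\Sigma[J]-\Sigma[B]\big). \tag{13}
$$

*Where all mutual distances exceed $\varepsilon$, the local $C^{1/3}$ norm of $B$ is at most $C\varepsilon^{-3}$.*

*Proof.* Let $B_0$ and $J_0$ be the averages, over permutations of the variables, of

$$
\nabla_xw(x,y)\cdot K(x,z)\qquad\text{and}\qquad\nabla_xw(x,y)\cdot[K(x,y)+K_0(x)],
$$

respectively. Both are odd, and $\dot U_w=N^{-2}(\Sigma[B_0]+\Sigma[J_0])$.

Integrate the six terms of $6B_0$ against $n(z)$. Two vanish because $w$ is canonical. By eqs. (6) and (7), the other four add up to $(\mathcal L_x+\mathcal L_y)w=h_f$. Hence

$$
B=B_0-\tfrac16\big[h_f(x,y)+h_f(y,z)+h_f(z,x)\big]
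$$

is canonical, and $\Sigma[B_0]=\Sigma[B]+\frac{N-2}2\Sigma[h_f]$. Together with eq. (11), this gives eq. (13) with $J=h_f-J_0$. The Hölder bound follows from eqs. (2) and (12). It remains to estimate the singularities.

*Three-body kernel.* Label the points so that $d=|x-y|\le\ell=\min(|x-z|,|y-z|)$. Both distances to $z$ then lie in $[\ell,2\ell]$. The identity

$$
\nabla_xG(x,y)\cdot K(x,z)+\nabla_xG(x,z)\cdot K(x,y)=0
$$

shows that $B_0$ is unchanged if $w$ is replaced by $w'=w-b_0G$ with $b_0$ constant. Choose for $b_0$ the value of $b$ at the given pair $(x,y)$. Then $|\nabla w'|\le C\Lambda(d)$ at that pair, and $|\nabla w'|\le C\Lambda(\ell)$ at the other two pairs. The four terms in which $z$ is an argument of $K$ are therefore at most $C\Lambda(d)/\ell$.

With $F=w'(\cdot,z)$, the remaining two terms equal

$$
[\nabla F(x)-\nabla F(y)]\cdot K(x,y)+\nabla F(y)\cdot[K(x,y)+K(y,x)].
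$$

We claim that $|\nabla F(x)-\nabla F(y)|\le C\Lambda(\ell)(d/\ell)^{1/3}$. For $d\ge\ell/2$ this follows from the gradient bound. For $d<\ell/2$, the second derivatives of $((b-b_0)G)(\cdot,z)$ are $O(1/\ell)$ on the segment $[x,y]$, while $\tilde w$ contributes $O(d^{1/3})$. Using eq. (3), we conclude that

$$
|B_0|\le C\Lambda(d)\,d^{-2/3}\ell^{-1/3}+C\Lambda(\ell)\,|1-x\bar y|^{-1},
$$

which belongs to $L^{5/2}$.

*Two-body kernel.* Since $\nabla_xG\cdot K=0$, we have $|\nabla_xw\cdot K|\le C\Lambda(d)/d$. Since $\partial_{\theta_x}\tilde w$ vanishes on the wall, $|\nabla_x\tilde w\cdot K_0|\le C\zeta(x)^{-2/3}$. The remaining part of $J_0$ is

$$
\frac b{4\pi}\,\partial_{\theta_x}G\,\Big(\frac1{\zeta(x)}-\frac1{\zeta(y)}\Big).
$$

Equation (2) gives $|\partial_{\theta_x}G|\le C\zeta(x)\zeta(y)/(d\,|1-x\bar y|^2)$, so this part is at most $C|1-x\bar y|^{-2}$. All three bounds belong to $L^{7/5}$. ∎

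### 3.3 Quasi-stationary ensemble

Let $U=U_w$ for $f=\log n$, and let $M=M_0\log N$. We define

$$
\nu=Z^{-1}e^{S}dX,\qquad S=\Sigma[\log n]+\min(-U,M), \tag{14}
$$

where $Z$ normalizes $\nu$. Thus $S=I_{\log n}$ unless $-U>M$. The cap prevents collapsed configurations from dominating when $w$ is attractive.

**Lemma 4.** *For a sufficiently large constant $M_0$ the following hold.*

*(a) We have $c\le Z\le C$ and $\nu(-U\ge M)\le CN^{-3}$. If $\nu(E_N)\to0$ for a sequence of events, then $P(E_N)\to0$.*

*(b) For every canonical kernel $h$ of $m=2$ or $3$ variables, and $4/3\le p\le2$,*

$$
\langle|\Sigma[h]|\rangle_\nu\le CN^{m/p}\|h\|_p .
$$

*(c) For each fixed $f$, outside a set of $\nu$-measure $CN^{-3}$,*

$$
\|\mu-n\|_*\le C\sqrt{\log N/N},\qquad |U_{w_f}|\le C\log N .
$$

*Proof. Step 1: tails under $P$.* We use the Giné–Latała–Zinn inequality in its undecoupled form [20]. If $k$ is symmetric and canonical, with $\|k\|_{L^2(n\otimes n)}\le\eta$ and $|k|\le A$, then

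$$
P(|U_k|\ge s)\le C_0\exp\Big[-\frac1{C_0}\min\Big\{\frac{s^2}{\eta^2},\frac s\eta,\Big(\frac{\sqrt N s}A\Big)^{2/3},\Big(\frac{Ns}A\Big)^{1/2}\Big\}\Big]
$$

with a universal constant $C_0$.

Suppose that instead of $|k|\le A$ we have $|k|\le C\Lambda(|x-y|)$. Apply the inequality to the centering of $k1_{|x-y|>N^{-j}}$, for which $A=O(\log N)$. Except with probability $O(N^{2-2j})$, no pair is closer than $N^{-j}$, and then the truncation changes $U_k$ by $o(1)$. Taking $j$ large, we obtain universal constants $C_1,c_1$ such that

$$
P(|U_k|\ge s)\le C_1e^{-c_1s/\eta} \tag{15}
$$

for $s$ up to any fixed multiple of $\log N$, once $N$ is large.

*Step 2: comparison with product measures.* The operator $-w$ on $L^2(n\,dx)$ is Hilbert–Schmidt, with eigenvalues $\lambda_j\le\gamma$. Its normalized eigenfunctions $e_j$ with $\lambda_j\neq0$ are bounded and have mean zero. Choose $q>1$ with $q\gamma<1$, and let $q'$ be the conjugate exponent. Write

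$$
-w=\sum_{j\le j_0}\lambda_je_j\otimes e_j+k,
$$

with $j_0$ so large that $\|k\|_{L^2(n\otimes n)}\le c_1/(8q')$. By eq. (15), the function $\Theta=e^{\min(|U_k|,M)}$ satisfies $\langle\Theta^{4q'}\rangle_P\le C$.

Let $\mathbf e$ be the vector with components $\sqrt{\lambda_j}e_j$, for $j\le j_0$ and $\lambda_j>0$. Put $Y=N^{-1/2}\sum_i\mathbf e(x_i)$. Then $-U\le|Y|^2/2+|U_k|+C$, and therefore

$$
e^{\min(-U,M)}\le C\Theta\,e^{\min(|Y|^2/2,M)}\le C\Theta\int_\Xi e^{\xi\cdot Y-|\xi|^2/2}d\xi,\qquad \Xi=\{|\xi|\le\sqrt{2M}+1\}.
$$

For the last inequality, apply Jensen's inequality on the unit ball centered at $Y\min(1,\sqrt{2M}/|Y|)$.

The covariance of $\mathbf e$ is at most $\gamma$. Taylor expansion thus gives $\langle e^{\xi\cdot Y}\rangle_P\le Ce^{\gamma|\xi|^2/2}$ for $|\xi|=O(\sqrt{\log N})$. Let $P_\xi=n_\xi^{\otimes N}$, with $n_\xi\propto ne^{\xi\cdot\mathbf e/\sqrt N}$. For $F\ge0$, Hölder's inequality gives

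$$
\langle e^{\xi\cdot Y}\Theta F\rangle_P\le\langle e^{\xi\cdot Y}F^{4/3}\rangle_P^{3/4}\langle e^{q\xi\cdot Y}\rangle_P^{1/(4q)}\langle\Theta^{4q'}\rangle_P^{1/(4q')}\le Ce^{q\gamma|\xi|^2/2}\|F\|_{L^{4/3}(P_\xi)}.
$$

Consequently,

$$
\langle e^{\min(-U,M)}F\rangle_P\le C\int_\Xi e^{-c|\xi|^2}\|F\|_{L^{4/3}(P_\xi)}\,d\xi. \tag{16}
$$

*Step 3: proof of (a).* Taking $F=1$ gives $Z\le C$. Jensen's inequality and $\langle U^2\rangle_P\le C$ give $Z\ge c$.

Choose $c_2>0$ with $(1+c_2)\gamma<1$. Step 2 also applies to $(1+c_2)w$ with the cap $(1+c_2)M$. Hence $P(-U\ge M)\le Ce^{-(1+c_2)M}$, and so $\nu(-U\ge M)\le Ce^{-c_2M}$. We take $M_0=3/c_2$.

Finally, $P(E)\le P(U>s)+Ce^s\nu(E)\le Cs^{-2}+Ce^s\nu(E)$ for every $s>0$. This proves the last assertion of (a).

*Step 4: proof of (b).* We may symmetrize $h$. Its Hoeffding decomposition with respect to $n_\xi$ is

$$
\Sigma[h]=\sum_{j=0}^m\binom mj\frac{(N-j)!}{(N-m)!}\,\Sigma[h^{(j)}].
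$$

Here $h^{(j)}$ is obtained by integrating $m-j$ variables against $n_\xi$ and centering the others with respect to $n_\xi$. Since $h$ is canonical for $n$ and $|n_\xi/n-1|\le C|\xi|/\sqrt N$,

$$
\|h^{(j)}\|_p\le C(|\xi|/\sqrt N)^{m-j}\|h\|_p .
$$

For martingale differences and $1\le p\le2$, the von Bahr–Esseen inequality states that $\langle|\sum d_i|^p\rangle\le2\sum\langle|d_i|^p\rangle$ [21]. Applying it successively in each index gives $\|\Sigma[h^{(j)}]\|_{L^p(P_\xi)}\le CN^{j/p}\|h^{(j)}\|_p$. Thus

$$
\|\Sigma[h]\|_{L^p(P_\xi)}\le C(1+|\xi|)^mN^{m/p}\|h\|_p,
$$

and eq. (16) yields (b).

*Step 5: proof of (c).* For independent samples from any law on a bounded planar set, the mean Kantorovich distance between the empirical measure and the law is $O(\sqrt{\log N/N})$ [22]. This distance dominates $\|\mu-n\|_*$.

Moving one particle changes $\|\mu-n\|_*$ by at most $2/N$. By the bounded-differences inequality and eq. (15), the $P$-probability that (c) fails is smaller than any prescribed power of $1/N$ when $C$ is large. It remains to use $\nu\le CN^{M_0}P$. ∎

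## 4. Long-Time Evolution

### 4.1 Method

Lemmas 3 and 4 give $\langle|\dot I_f|\rangle_\nu\le CN^{-1/2}$, which would suffice for times $o(N^{1/2})$. To go further we cancel most of the three-body term. Three-body resonances obstruct an exact cancellation, but Lemma 1 shows that they carry little weight.

**Lemma 5.** *There is an absolute constant $\kappa\in(0,1/42]$ with the following property. For each $f$ there is a function $\Gamma_f(X)$ such that*

$$
\langle|\dot I_f+\dot\Gamma_f|\rangle_\nu\le CN^{-1/2-3\kappa},\qquad|\Gamma_f|\le CN^{5/4}\|\mu-n\|_*^3,\qquad|\dot\Gamma_f|\le CN^{5/4}.
$$

*Proof. Step 1: truncation.* Let $B_R$ be the orthogonal projection of $B$ onto products of three Dirichlet eigenfunctions of $D$, each with eigenvalue at most $R^2$. It is symmetric and odd. It is a sum of $O(R^6)$ products with bounded coefficients. Each factor has a single angular mode $|m|\le R$ and $H^4$ norm $O(R^4)$.

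Cut $B$ off smoothly within distance $2\varepsilon$ of the diagonals and the wall. Since $B\in L^{5/2}$, the $L^2$ error is $O(\varepsilon^{1/10})$. Then mollify at scale $\varepsilon^{12}$. By the Hölder bound of Lemma 3, the further error is $O(\varepsilon)$, and the result has $H_0^1$ norm $O(\varepsilon^{-15})$. Choosing $\varepsilon=R^{-1/16}$ gives

$$
\|B-B_R\|_2\le C(\varepsilon^{1/10}+\varepsilon^{-15}/R)\le CR^{-\alpha},\qquad\alpha=1/160. \tag{17}
$$

*Step 2: time averaging.* Put $\mathcal L_3=\mathcal L_x+\mathcal L_y+\mathcal L_z$ and $t_0=R^{55}$. Define

$$
W=-\frac12\int_{-t_0}^{t_0}\operatorname{sgn}(t)\Big(1-\frac{|t|}{t_0}\Big)e^{t\mathcal L_3}B_R\,dt .
$$

Then

$$
B':=\mathcal L_3W=B_R-\frac1{2t_0}\int_{-t_0}^{t_0}e^{t\mathcal L_3}B_R\,dt. \tag{18}
$$

Reflection anticommutes with $\mathcal L_3$, so $B'$ is odd.

After multiplication by $\sigma^{1/2}$ in each variable, $e^{t\mathcal L_3}$ becomes unitary. Split each factor of each product using $\Pi$ and $1-\Pi$.

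The terms containing no $\Pi$ add up to zero. Indeed, the rotation-invariant part of the range of $(1-\Pi)^{\otimes3}$ is spanned by products of three radial functions and by permutations of $v_+\otimes v_-\otimes(\text{radial})$. Each of these is fixed by reflection, combined in the second case with a transposition. Each is therefore orthogonal to every symmetric odd kernel.

For every other term, the spectral measure is a convolution of three measures. One of them belongs to $m\mathcal A$ with $|m|\ge1$ and is controlled by Lemma 1. Its mass on any interval of length $2\eta$ is $O(R^8\eta^{1/2})$, and the same then holds for the convolution. Time averaging multiplies the component of frequency $\omega$ by $\sin(\omega t_0)/(\omega t_0)$. The average in eq. (18) thus has $L^2$ norm at most

$$
CR^{10}\big(\eta^{1/4}+(\eta t_0)^{-1}\big).
$$

Taking $\eta=R^{-44}$ and using eq. (17), we obtain $\|B-B'\|_2\le CR^{-\alpha}$.

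*Step 3: regularity of $W$.* In mode $m$, the function $u_t=e^{t\mathcal L}u$ stays bounded in $L^2$ and solves

$$
u_t=e^{imt\Omega}u-im\int_0^te^{im(t-s)\Omega}G\sigma u_s\,ds.
$$

It vanishes on the wall if $u$ does. Using $G:H^j\to H^{j+2}$ for $j=0,2$ bounds $\|u_t\|_{H^4}$ by $C\|u\|_{H^4}$ times a fixed power of $1+|mt|$. Since $H^4\subset C^2$, the kernel $W$ is a superposition of products $u_1\otimes u_2\otimes u_3$ of test functions. Their total weight, measured by $\prod_j\|u_j\|_{C^2}$, is at most $CR^\beta$ with an absolute exponent $\beta$.

*Step 4: the corrector.* Choose $R=N^{1/(4\beta)}$ and set

$$
\Gamma_f=N\int W\,d(\mu-n)^{\otimes3}.
$$

The two pointwise bounds in the lemma follow from Step 3 and eq. (5).

For a test function $u$ we have $h_u=\bar h_u+\mathcal Lu(x)+\mathcal Lu(y)$. Equation (4) and Lemma 4(b) then give

$$
\frac d{dt}\int u\,d(\mu-n)=\int\mathcal Lu\,d(\mu-n)+r_u,\qquad\langle|r_u|\rangle_\nu\le\frac CN\|u\|_{C^2},
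$$

and $|r_u|\le C\|u\|_{C^2}$ pointwise. Apply the product rule to $\Gamma_f$, and bound the two undifferentiated factors in each remainder by Lemma 4(c). Up to an error $O(N^{-3/4}\log N)$ in $L^1(\nu)$, the derivative $\dot\Gamma_f$ equals

$$
N\int B'\,d(\mu-n)^{\otimes3}=N^{-2}\sum_{i,j,k}\overline{B'}(x_i,x_j,x_k).
$$

By oddness, $\overline{B'}(x,x,x)=0$ and $\overline{B'}(x,x,y)$ is canonical. Since $|\overline{B'}|\le CN^{1/4}$, Lemma 4(b) shows that repeated indices contribute $O(N^{-3/4})$. Combining this with eq. (13), and applying Lemma 4(b) to $\overline{B'}-B$ with $p=2$ and to $J$ with $p=7/5$, we get

$$
\langle|\dot I_f+\dot\Gamma_f|\rangle_\nu\le C\big(R^{-\alpha}N^{-1/2}+N^{-4/7}+N^{-3/4}\log N\big).
$$

The lemma follows with $3\kappa=\min\{\alpha/(4\beta),1/14\}$. ∎

### 4.2 Results

#### 4.2.1 Lifetime of single-peaked states

**Theorem.** *There is an absolute constant $\kappa>0$ with the following property. Let $n$ be admissible, let $f$ be a smooth function of $|x|^2\in[0,1]$, and put $t_N=N^{1/2+\kappa}$. Let the initial positions in eq. (1) be independent with density $n$. Then, with probability tending to one as $N\to\infty$,*

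$$
\sup_{0\le t\le t_N}\|\mu_t-n\|_*\le C\sqrt{\frac{\log N}N}, \tag{19}
$$

$$
\sup_{0\le t\le t_N}\Big|\int f\,d\mu_t-\int f\,d\mu_0\Big|\le C\,\frac{\log N}N. \tag{20}
$$

*If instead $X_0$ has the law $\nu$ of eq. (14), these bounds hold with probability at least $1-CN^{-\kappa}$. In that case the law of $X_t$ is within $CN^{-\kappa}$ of $\nu$ in total variation for every $t\in[0,t_N]$.*

*Proof.* By Lemma 4(a), it suffices to start from $\nu$. Put $\varepsilon=N^{-\kappa}$. Let $\tau$ be the first time at which $|S(X_t)-S(X_0)|=\varepsilon$, or $t_N$ if that is earlier. For $t\le\tau$ we have $e^{S(X_0)}\le e^\varepsilon e^{S(X_t)}$. Conservation of phase volume therefore gives

$$
\langle1_{t\le\tau}F(X_t)\rangle_\nu\le e^\varepsilon\langle F\rangle_\nu\qquad\text{for all }F\ge0. \tag{21}
$$

Apply eq. (21) to the exceptional set of Lemma 4(c) at each of the times $j/N\le t_N$. There are at most $N^2$ such times. Except with probability $C/N$, the bounds of Lemma 4(c) thus hold at all of these times up to $\tau$. By eq. (5), the bound in eq. (19) then holds on all of $[0,\tau]$. On this interval Lemma 5 gives

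$$
|\Gamma_f|+|\Gamma_{\log n}|\le CN^{-1/4}(\log N)^{3/2}\le\varepsilon/8 .
$$

Along a trajectory, $S$ is absolutely continuous. At almost every time, $\dot S=\dot I_{\log n}$ if $-U<M$, and $|\dot S|\le CN$ otherwise. Lemmas 4(a) and 5 hence give $\langle|\dot S+\dot\Gamma_{\log n}|\rangle_\nu\le CN^{-1/2-3\kappa}$. By eq. (21),

$$
\Big\langle\int_0^\tau\big(|\dot S+\dot\Gamma_{\log n}|+|\dot I_f+\dot\Gamma_f|\big)dt\Big\rangle_\nu\le CN^{-2\kappa}.
$$

By Markov's inequality, the integral is at most $\varepsilon/2$ except with probability $CN^{-\kappa}$.

Outside the two exceptional events, $|S(X_\tau)-S(X_0)|\le3\varepsilon/4$. This forces $\tau=t_N$ and proves eq. (19).

On the same event $I_f$ varies by less than $\varepsilon$, and $|U_{w_f}|\le C\log N$ at the times $j/N$. So $\Sigma[f]=I_f+U_{w_f}$ stays within $C\log N$ of its initial value at these times. Between consecutive times it changes by $O(1)$, by eq. (5). This proves eq. (20).

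Finally, eq. (21) gives $\nu(X_t\in E)\le\nu(\tau<t_N)+e^\varepsilon\nu(E)$ for every Borel set $E$. The total variation bound follows. ∎

#### 4.2.2 Ergodicity

Many admissible profiles share the same constants of motion.

**Corollary.** *Let $n_*$ be a bounded, nonincreasing, radial probability density that is smooth, with negative radial derivative, on some annulus. For every $k$ there is a $k$-parameter family of distinct admissible profiles $n$ with*

$$
H[n]=H[n_*],\qquad L[n]=L[n_*].
$$

*The family can be chosen arbitrarily close to $n_*$ in $L^2$. Each member persists up to time $t_N$ in the sense of the Theorem.*

*Proof.* Regard $n_*$ as a function of $s=r^2$, extended by constants outside $[0,1]$. Mollify it at scale $\varepsilon$, add $\varepsilon(2-s)$, and normalize. The resulting profiles $n_\varepsilon$ are admissible. They converge to $n_*$ in $L^2$, and in $C^1$ on a smaller closed annulus.

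The variations of mass, $L$ and $H$ at $n_*$ are $1$, $r^2$ and $Gn_*$. These are linearly independent on the annulus, because $\nabla Gn_*=-\Omega_*x$ and $r\Omega_*'=n_*-2\Omega_*<0$ there. We can therefore choose linearly independent smooth radial functions $\chi_1,\dots,\chi_{k+3}$, supported in the smaller annulus, such that

$$
(c_j)\mapsto(\text{mass},L,H)\Big[n_*+\sum_jc_j\chi_j\Big]
$$

has rank three at the origin.

The corresponding maps for $n_\varepsilon$ converge to this one in $C^1$ near the origin. By the implicit function theorem, for small $\varepsilon$ they take the value $(1,L[n_*],H[n_*])$ on a $k$-dimensional manifold arbitrarily near the origin. For small $c_j$, the profiles $n_\varepsilon+\sum c_j\chi_j$ on this manifold are admissible. ∎

The restricted minimum enstrophy profiles of refs. 4 and 5 satisfy the hypothesis on $n_*$. At their energy and angular momentum there are thus infinitely many quasi-stationary states.

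For each of these states, eq. (19) shows that the time average of $\mu_t$ over any subinterval of $[0,t_N]$ converges to its own initial profile. No rule that predicts the density from $N$, $H[n]$ and $L[n]$ alone can therefore be valid on this time scale. This applies to the maximum one-body entropy, the minimum enstrophy, and the Tsallis entropy with any fixed index.

#### 4.2.3 Peak density and relaxation rate

Take for $f$ a radial bump of fixed width and unit integral at the center of the trap. Equation (20) shows that the coarse-grained peak density is conserved to accuracy $O(\log N/N)$. Its fluctuation from sample to sample is of order $N^{-1/2}$, so the system remembers even the sampling noise of its initial radial profile.

A steady relaxation on a time scale proportional to $N$ would change a radial observable by an amount of order $t_N/N=N^{-1/2+\kappa}$. Equation (20) excludes this for admissible profiles. The mean rate of change over $[0,t_N]$ is at most

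$$
CN^{-3/2-\kappa}\log N .
$$

This is a rigorous form of kinetic blocking on that interval, with collective effects and close encounters included.

## 5. Summary and Discussion

For the point vortex model in a disk and every admissible single-peaked profile, we have shown that

(i) the profile persists up to time $N^{1/2+\kappa}$;

(ii) its radial observables are constant to accuracy $O(\log N/N)$ during this time;

(iii) the ensemble (14) is stationary on the full $N$-particle phase space during this time, up to an error $O(N^{-\kappa})$;

(iv) infinitely many other profiles with the same energy and angular momentum have these properties.

Statement (iv) replaces the numerical comparison of two states in ref. 5 by a proof for families of any finite dimension. The exponent in (i) exceeds the exponent $1/8$ of ref. 11, and it is obtained without smoothing the interaction.

The ensemble has a simple interpretation. If the function $g$ in Lemma 2 is affine on the spectrum, then $w_0$ is a constant multiple of $G$, and $n$ is a Gibbs–Boltzmann profile. For other profiles, $b(x,y)$ acts as an inverse temperature that depends on the radii of the two particles. Monotonicity of $\Omega$ is what makes this function smooth.

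The result has several limits. It starts from a single-peaked state and does not describe how an unstable ring selects one. It says nothing about vortex crystals or about the fluid entropy theory, which uses more initial data than $H$ and $L$. The density must be positive up to the wall, although it may be arbitrarily small there. Profiles with an empty outer region are thus covered only through approximation, with constants that depend on the approximating profile.

Finally, the constant $\kappa$ given by the proof is very small and has not been optimized. The Theorem does not exclude thermalization at later times, and the lifetime of order $N^2$ predicted by kinetic theory [9] remains unproved.

## References

1. L. Onsager: Nuovo Cimento Suppl. **6** (1949) 279.
2. J. Miller: Phys. Rev. Lett. **65** (1990) 2137; R. Robert and J. Sommeria: J. Fluid Mech. **229** (1991) 291.
3. C. E. Leith: Phys. Fluids **27** (1984) 1388; B. M. Boghosian: Phys. Rev. E **53** (1996) 4754.
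4. X.-P. Huang and C. F. Driscoll: Phys. Rev. Lett. **72** (1994) 2187.
5. R. Kawahara and H. Nakanishi: *Quasi-stationary States of Two-Dimensional Electron Plasma Trapped in Magnetic Field*, arXiv:cond-mat/0509239.
6. V. I. Arnold: Sov. Math. Dokl. **6** (1965) 773; M. Dolce and T. D. Drivas: Arch. Ration. Mech. Anal. **246** (2022) 735.
7. K. M. Khanin: Physica D **4** (1982) 261.
8. D. H. E. Dubin and T. M. O'Neil: Phys. Rev. Lett. **60** (1988) 1286; P.-H. Chavanis and M. Lemou: arXiv:cond-mat/0703023.
9. J.-B. Fouvry and P.-H. Chavanis: arXiv:2505.07332.
10. S. Schochet: Commun. Pure Appl. Math. **49** (1996) 911; P.-E. Jabin and Z. Wang: Invent. Math. **214** (2018) 523; S. Serfaty: Duke Math. J. **169** (2020) 2887.
11. E. Caglioti and F. Rousset: J. Stat. Phys. **129** (2007) 241; Commun. Math. Sci. **5**, Suppl. 1 (2007) 11.
12. M. Duerinckx and P.-E. Jabin: arXiv:2401.01940.
13. M. Duerinckx and P.-E. Jabin: arXiv:2605.28979.
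14. A. Carati: J. Stat. Phys. **128** (2007) 1057.
15. N. Tzvetkov: Forum Math. Sigma **3** (2015) e28.
16. D. Dürr and M. Pulvirenti: Commun. Math. Phys. **85** (1982) 265.
17. J.-M. Delort: J. Am. Math. Soc. **4** (1991) 553.
18. L. N. Howard: J. Fluid Mech. **10** (1961) 509; R. J. Briggs, J. D. Daugherty and R. H. Levy: Phys. Fluids **13** (1970) 421.
19. R. A. Smith and M. N. Rosenbluth: Phys. Rev. Lett. **64** (1990) 649.
20. E. Giné, R. Latała and J. Zinn: *Exponential and Moment Inequalities for U-statistics*, arXiv:math/0003228, §3; V. H. de la Peña and S. J. Montgomery-Smith: Ann. Probab. **23** (1995) 806.
21. B. von Bahr and C.-G. Esseen: Ann. Math. Stat. **36** (1965) 299.
22. S. Bobkov and M. Ledoux: *A simple Fourier analytic proof of the AKT optimal matching theorem*, arXiv:1909.06193, Theorem 3 and the remarks following it.
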